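\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ReP}{\operatorname{Re}}

\begin{document}

\title{A short proof of the area law for three-dimensional U(1) lattice gauge
theory with the Wilson action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an elementary proof of Tomar's theorem that Wilson loops in
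three-dimensional U(1) lattice gauge theory with the Wilson action obey an area
law at every coupling $\beta$. In every finite box, the expectation of an
$R\times T$ loop is at most $e^{-\sigma(\beta)RT}$, with
$\sigma(\beta)\ge\frac49e^{-9\beta/2}$. Reversing the couplings along a column of
plaquettes that pierces the loop changes the sign of the expectation. We reverse
them one at a time, and bound the effect of each reversal by Ginibre's
duplication formula and Jensen's inequality. The result is a differential
inequality in $\beta$ of the kind found by Lebowitz and Pfister for the Ising
surface tension. No cluster expansion or multiscale analysis is needed. The area
law follows also for closed subgroups of U($n$) that contain the scalars, and for
all smooth, even, positive U(1) plaquette weights.

\smallskip\noindent
\textbf{Mathematics Subject Classification (2020)} 81T25, 82B20
\end{abstract}

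\section{Introduction}\label{sec:1}

\subsection{The model and the main result}\label{ssec:1.1}

Polyakov \cite{Po77} predicted that magnetic monopoles make compact U(1) gauge
theory in three dimensions confining, however weak the coupling. This is a
theorem of G\"opfert and Mack \cite{GM82} for the Villain action, and a recent
theorem of Tomar \cite{Tom26} for the Wilson action. Both proofs are long and go
through the analysis of Debye screening in the monopole gas. Here we derive the
second theorem, in a stronger form, from four short lemmas about the Wilson
measure itself.

\begin{definition}[Wilson measure and Wilson loop]\label{def:model}
Let $\Lambda\subset\ZZ^3$ be a finite box, with edge set $E$ and plaquette set
$P$, and let $\TT=\RR/2\pi\ZZ$. For $\theta\in\TT^E$, write $\theta_p$ for the
oriented sum of $\theta$ around the plaquette $p$, and $\theta_C$ for its
oriented sum along a closed path $C$. The \emph{Wilson measure} at coupling
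$\beta>0$, with free boundary conditions, is the probability measure on $\TT^E$
proportional to
\[
\exp\Bigl(\beta\sum_{p\in P}\cos\theta_p\Bigr)\,d\theta .
\]
Its expectation is $\ex{\cdot}_{\Lambda,\beta}$. The \emph{Wilson loop} of a
rectangle $C$, lying in a lattice plane parallel to two of the axes, is
$\ex{\cos\theta_C}_{\Lambda,\beta}$.
\end{definition}

One constant enters the result. Let $v$ be the Green function of $-\Delta$ on
$\ZZ^3$, recalled in \eqref{eq:green}. Its value $v(0)=0.25273\ldots$ is given by
Watson's integral \cite{Wat39}, and we put
\[
\gamma:=\pi^2v(0)=2.49435\ldots<\tfrac52 .
\]

\begin{theorem}[Main theorem]\label{thm:main}
For every $\beta>0$, every rectangle $C$ with sides $R,T\ge1$ and every finite
box $\Lambda\supseteq C$,
\begin{equation}\label{eq:main}
0\le\ex{\cos\theta_C}_{\Lambda,\beta}\le e^{-\sigma(\beta)RT},
\end{equation}
where
\begin{equation}\label{eq:sigma}
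\sigma(\beta):=\int_\beta^\infty\frac{2e^{-\gamma b}}{e^{2b}-1}\,db
\ \ge\ \frac49\,e^{-9\beta/2}.
\end{equation}
\end{theorem}

This contains every assertion of \cite[Theorem~1.2]{Tom26}. That theorem gives
the bound $\exp(-\sigma RT+c(R+T))$ for $\min(R,T)\ge R_1(\beta)$, with an
absolute constant $c$. For each $K>377.38$ and all $\beta\ge\beta_0(K)$ it gives
\[
\sigma\ge5.4\cdot10^{-24}\,(K\beta)^{-1/2}e^{-2.49436\,K\beta},
\]
and it asserts that the constants chosen at $\beta_0(K)$ remain valid for smaller
$\beta$. By \eqref{eq:main} and \eqref{eq:sigma}, and because $\sigma(\beta)$ is
decreasing, all of this holds for every $K\ge2$ with $c=0$, $R_1=1$ and
$\beta_0(K)=1$. We do not claim that the exponent $9/2$ is optimal.

\begin{corollary}[Groups containing the scalars]\label{cor:groups}
Let $G$ be a closed subgroup of $U(n)$ that contains $zI$ whenever $|z|=1$.
Consider the probability measure on $G^E$ proportional to
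$w(U)\exp(\beta\sum_p\ReP\Tr U_p)\,dU$, where $w\ge0$ has finite positive
integral and is unchanged when any link is multiplied by such a scalar. Then,
for $\beta$, $C$ and $\Lambda$ as in Theorem~\ref{thm:main}, the holonomy $U_C$
satisfies $|\ex{\Tr U_C}|\le n\,e^{-\sigma(n\beta)RT}$.
\end{corollary}

The pure gauge theory has $w=1$. Integrating out a Higgs field in a
representation that is trivial on the scalars produces other such weights $w$.

\begin{corollary}[Other plaquette actions]\label{cor:actions}
Let $f(x)=\sum_{m\ge0}f_m\cos mx$ have real coefficients with
$0<\beta_f:=\sum_mm^2|f_m|<\infty$. Under the probability measure on $\TT^E$
proportional to $\exp(\sum_pf(\theta_p))\,d\theta$ we have
$|\ex{\cos\theta_C}|\le e^{-\sigma(\beta_f)RT}$, for $C$ and $\Lambda$ as in
Theorem~\ref{thm:main}.
\end{corollary}

\subsection{Background}\label{ssec:1.2}

\emph{The Villain action.} The proof in \cite{GM82} rewrites the model as a
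Coulomb gas, and combines an iterated Mayer expansion with a cluster expansion at
the Debye length. The logarithm of the Villain weight is smooth and even, so
Corollary~\ref{cor:actions} gives another proof of the area law for this action.
It does not recover the finer weak-coupling bound of \cite{GM82} on the string
tension.

\emph{The Wilson action.} The area law for small $\beta$ is due to Osterwalder
and Seiler \cite{OS78}. For all $\beta$, Glimm and Jaffe \cite{GJ77} showed that
the potential between static charges grows at least logarithmically. Fr\"ohlich
\cite{Fr79} transferred such bounds to groups containing the scalars; see also
\cite{Ch26}. The only earlier proof of the area law at all $\beta$ that we know
of is \cite{Tom26}. It dominates the Wilson loop by Villain loops with randomly
frozen plaquettes, regularizes the frozen set, and carries out the expansions of
\cite{GM82} on the resulting domains. We use no result of \cite{GM82} or
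\cite{Tom26}.

\emph{Related work.} The closest precedent for our method is the proof by
Lebowitz and Pfister \cite{LP81} that the Ising model has positive surface
tension whenever it has a spontaneous magnetization; \cite[Appendix~A]{Se23} is a
recent account, and \cite{GPPS25} adapts it to the $\varphi^4$ model. They
differentiate in $\beta$, estimate each term by an inequality of Lebowitz
\cite{Le77}, and telescope along the lattice lines that cross the interface. We
take this scheme from them. The identity behind Lemma~\ref{lem:ginibre} is
Ginibre's \cite{Gi70}, and its use for couplings of either sign is in the spirit
of \cite{Le77,MMSP78}. Reversed couplings along a dual path are the disorder
variables of Kadanoff and Ceva \cite{KC71} and 't~Hooft \cite{tH78}. The idea that
confinement follows when magnetic flux can spread cheaply appears in
\cite{MP79,TY85}. The shift of variables in Lemma~\ref{lem:cost} is a standard
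spin-wave device; compare \cite{FP83}. What we add is the combination of these
ideas. The free energy of half a monopole is finite at every $\beta$, and an
interpolation in one coupling at a time lets this fact play the part of the
spontaneous magnetization.

\subsection{Strategy}\label{ssec:1.3}

We give each plaquette its own real coupling $J_p$. Let $Z(J)$ be the partition
function, $W(J)$ the Wilson loop, and $\partial_p=\partial/\partial J_p$. There
are three steps.

\emph{(i) Domination} (Section~\ref{sec:2}). The function
$Z(J)^2\partial_pW(J)$ is a power series in $J$ with nonnegative coefficients. On
$[-\beta,\beta]^P$ its modulus is therefore largest at the constant coupling
$\beta$.

\emph{(ii) Reversal of a column} (Section~\ref{sec:3}). Let $p_0,\dots,p_H$ be a
stack of parallel plaquettes that runs through the loop from one face of the box
to the opposite face. We move their couplings from $\beta$ to $-\beta$ in turn,
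and write $J^{k,t}$ for the couplings at the moment when $p_k$ carries the value
$t$. At the end $W$ has changed sign. In between, the reversed plaquettes carry a
flux $\pi$ to a point inside the box. A change of variables spreads this flux
into a Coulomb field, which has finite energy in three dimensions. Hence $Z$
drops by at most a factor that depends only on $\beta$.

\emph{(iii) Differential inequality} (Section~\ref{sec:4}). The first two steps
give the chain
\begin{align}
2W(\beta)&=\sum_{k=0}^H\int_{-\beta}^{\beta}\partial_{p_k}W(J^{k,t})\,dt
\label{eq:chain1}\\
&\le\sum_{k=0}^H\partial_{p_k}W(\beta)\int_{-\beta}^{\beta}
\frac{Z(\beta)^2}{Z(J^{k,t})^2}\,dt\label{eq:chain2}\\
&\le e^{\gamma\beta}\bigl(e^{2\beta}-1\bigr)\sum_{k=0}^H\partial_{p_k}W(\beta).
\label{eq:chain3}
\end{align}
There are $RT$ disjoint columns through the loop, so $dW/d\beta$ is at least
$RT\cdot W$ times a positive function of $\beta$. Since $W\le1$ at all larger
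couplings, $W(\beta)$ must be exponentially small in $RT$.

The two corollaries are deduced in Section~\ref{sec:5}, on which the main theorem
does not depend.

\subsection{Conventions}\label{ssec:1.4}

\emph{Geometry.} We fix $C$ and $\Lambda$. By the symmetries of the lattice we
may assume that $C$ is horizontal and runs counterclockwise, and that the third
coordinate ranges over $0,\dots,H$ in $\Lambda$, where $H\ge0$. Each plaquette is
oriented by the right-hand rule, with its normal in the positive direction of a
coordinate axis. Let $S$ be the set of the $RT$ horizontal plaquettes enclosed by
$C$. The notation $a_p$, $a_C$ applies also to $a\in\RR^E$, and
$a_C=\sum_{p\in S}a_p$.

\emph{Couplings.} Integrals over $\TT^E$ are taken with respect to the Haar
probability measure. For $J\in\RR^P$ we put
\[
Z(J):=\int e^{\sum_pJ_p\cos\theta_p}\,d\theta,\qquad
\ex{\Phi}_J:=\frac1{Z(J)}\int\Phi(\theta)\,e^{\sum_pJ_p\cos\theta_p}\,d\theta,
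\qquad W(J):=\ex{\cos\theta_C}_J .
\]
A number $\beta$ in place of $J$ stands for the constant vector. Thus
$W(\beta)=\ex{\cos\theta_C}_{\Lambda,\beta}$, and its derivative in $\beta$ is
$W'(\beta)=\sum_{p\in P}\partial_pW(\beta)$.

\section{Ginibre's formula with signed couplings}\label{sec:2}

In this section we bound the derivatives of $W$ at couplings of arbitrary sign by
those at constant coupling.

\begin{lemma}[Domination]\label{lem:ginibre}
Let $\beta\ge0$ and $J\in[-\beta,\beta]^P$. For every $p\in P$,
\[
Z(J)^2\,|\partial_pW(J)|\le Z(\beta)^2\,\partial_pW(\beta).
\]
In particular $\partial_pW(\beta)\ge0$.
\end{lemma}

\begin{proof}
The derivative $\partial_pW(J)$ is the covariance of $\cos\theta_C$ and
$\cos\theta_p$. Writing it with two independent copies, we get
\[
Z(J)^2\partial_pW(J)=\frac12\iint(\cos\theta_C-\cos\theta'_C)
(\cos\theta_p-\cos\theta'_p)\,
e^{\sum_qJ_q(\cos\theta_q+\cos\theta'_q)}\,d\theta\,d\theta' .
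\]
Substitute $(\theta,\theta')=(\phi+\psi,\phi-\psi)$. This is a continuous
homomorphism of the compact group $\TT^E\times\TT^E$ onto itself, so it preserves
the Haar probability measure. Since
$\cos(x+y)-\cos(x-y)=-2\sin x\sin y$ and $\cos(x+y)+\cos(x-y)=2\cos x\cos y$,
\begin{align*}
Z(J)^2\partial_pW(J)
&=2\iint\sin\phi_C\sin\phi_p\,\sin\psi_C\sin\psi_p\,
e^{\sum_q2J_q\cos\phi_q\cos\psi_q}\,d\phi\,d\psi\\
&=2\sum_{r\in\{0,1,2,\dots\}^P}\ \prod_q\frac{(2J_q)^{r_q}}{r_q!}\,
\biggl(\int\sin\phi_C\sin\phi_p\prod_q(\cos\phi_q)^{r_q}\,d\phi\biggr)^{2}.
\end{align*}
In the second line we expanded the exponential, whose series converges absolutely
and uniformly. The result is a power series in $J$ with nonnegative coefficients,
and the lemma follows by comparing it term by term with its value at $\beta$.
\end{proof}

\section{Reversing the couplings along a column}\label{sec:3}

In this section we follow $W$ and $Z$ while the couplings in one column change
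sign. Fix a plaquette of $S$. Its \emph{column} consists of its vertical
translates $p_0,\dots,p_H\in P$, where $p_k$ lies at height $k$. For
$0\le k\le H+1$ let
\[
A_k:=\{p_j:\ 0\le j<k\},
\]
so that $A_0$ is empty and $A_{H+1}$ is the whole column. For $0\le k\le H$ and
$-\beta\le t\le\beta$ define $J^{k,t}\in[-\beta,\beta]^P$ by
\[
J^{k,t}_p:=\begin{cases}-\beta,&p\in A_k,\\ t,&p=p_k,\\ \beta,&\text{otherwise.}
\end{cases}
\]
Then $J^{0,\beta}=\beta$, and $J^{k,-\beta}=J^{k+1,\beta}$ for $k<H$. In the final
vector $J^{H,-\beta}$ the whole column is reversed.

\subsection{Spreading the flux}\label{ssec:3.1}

Regard $F\in\RR^P$ as a flux through the plaquettes in the direction of their
normals. For a unit cube $Q$ of $\Lambda$, let $\dv F(Q)$ be the total flux out of
$Q$. We use the Poincar\'e lemma for a box:
\begin{equation}\label{eq:poincare}
\text{if $\dv F=0$ on all cubes of $\Lambda$, then some $a\in\RR^E$ has $a_p=F_p$
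for all $p\in P$.}
\end{equation}
To construct $a$, set it to zero on the vertical edges. In the bottom layer set it
to zero on the edges in the first direction, and solve $a_p=F_p$ along each row of
plaquettes. The equations for the vertical plaquettes then determine $a$ on the
higher layers, one after another. The remaining equations, for the horizontal
plaquettes, propagate upwards because both $F$ and $(a_p)_p$ have zero divergence.

We also need the Green function
\begin{equation}\label{eq:green}
v(x):=\int_{[-\pi,\pi]^3}\frac{e^{i\xi\cdot x}}{\varepsilon(\xi)}\,
\frac{d\xi}{(2\pi)^3},\qquad
\varepsilon(\xi):=\sum_{j=1}^3|1-e^{i\xi_j}|^2,\qquad x\in\ZZ^3 .
\end{equation}
The integral converges, since $\varepsilon(\xi)\ge4|\xi|^2/\pi^2$ and the
dimension is three. By Fourier inversion and by Parseval's identity,
\begin{equation}\label{eq:energy}
\sum_{y\sim x}\bigl(v(x)-v(y)\bigr)=\one_{x=0},\qquad
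\sum_{\{x,y\}:\,x\sim y}\bigl(v(x)-v(y)\bigr)^2
=\int_{[-\pi,\pi]^3}\frac{\varepsilon(\xi)}{\varepsilon(\xi)^2}\,
\frac{d\xi}{(2\pi)^3}=v(0).
\end{equation}

\begin{lemma}[Half a monopole has finite energy]\label{lem:flux}
For each $0\le k\le H+1$ there are $a\in\RR^E$ and $F\in\RR^P$ with
\[
a_p=\pi\one_{A_k}(p)+F_p\quad(p\in P),\qquad\sum_{p\in P}F_p^2\le\gamma .
\]
For $k=0$ and $k=H+1$ one can take $F=0$.
\end{lemma}

\begin{proof}
For $k=0$ and $k=H+1$ the flux $\one_{A_k}$ has zero divergence on every cube of
$\Lambda$, and \eqref{eq:poincare} applies. Let $1\le k\le H$, and let $Q_k$ be
the cube between $p_{k-1}$ and $p_k$. The divergence of $\one_{A_k}$ is $-1$ on
$Q_k$ and $0$ on the other cubes of $\Lambda$. Label the unit cubes of the whole
lattice by $\ZZ^3$, with $Q_k$ as the origin. If the normal of $p$ points from the
cube $x$ to the cube $y$, put $F_p:=\pi(v(x)-v(y))$. By \eqref{eq:energy},
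$\dv F$ is $\pi$ on $Q_k$ and $0$ on the other cubes, and
$\sum_{p\in P}F_p^2\le\pi^2v(0)=\gamma$. Now apply \eqref{eq:poincare} to
$\pi\one_{A_k}+F$.
\end{proof}

\subsection{The loop and the partition function}\label{ssec:3.2}

\begin{lemma}[Complete reversal]\label{lem:sign}
$W(J^{H,-\beta})=-W(\beta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flux} there is $a$ with $a_p=\pi$ on the column and $a_p=0$
elsewhere. The column contains exactly one plaquette of $S$, so $a_C=\pi$. The
substitution $\theta\mapsto\theta+a$ therefore turns the couplings $J^{H,-\beta}$
into $\beta$, and $\cos\theta_C$ into $-\cos\theta_C$.
\end{proof}

\begin{lemma}[Partial reversal]\label{lem:cost}
For $0\le k\le H$ and $|t|\le\beta$,
\[
Z(J^{k,t})\ge e^{-\gamma\beta/2-(\beta-|t|)}\,Z(\beta).
\]
\end{lemma}

\begin{proof}
Write $J=J^{k,t}$. Let $A=A_k$ if $t\ge0$ and $A=A_{k+1}$ if $t<0$, so that
$J_p=-|J_p|$ on $A$ and $J_p=|J_p|$ off $A$. Take $a$ and $F$ from
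Lemma~\ref{lem:flux} for this set. Then
$J_p\cos(\theta_p+a_p)=|J_p|\cos(\theta_p+F_p)$ for every $p$, and the
substitution $\theta\mapsto\theta+a$ gives
\[
\frac{Z(J)}{Z(\beta)}=\Bigl\langle\exp\sum_p\bigl(|J_p|\cos(\theta_p+F_p)
-\beta\cos\theta_p\bigr)\Bigr\rangle_\beta .
\]
The symmetry $\theta\mapsto-\theta$ shows that $\ex{\sin\theta_p}_\beta=0$. Hence,
by Jensen's inequality,
\[
\log\frac{Z(J)}{Z(\beta)}\ge-\sum_p\bigl(\beta-|J_p|\cos F_p\bigr)
\ex{\cos\theta_p}_\beta .
\]
Here $\ex{\cos\theta_p}_\beta\le1$ and
\[
0\le\beta-|J_p|\cos F_p\le(\beta-|J_p|)+\tfrac12\beta F_p^2 .
\]
It remains to note that $\sum_p(\beta-|J_p|)=\beta-|t|$ and
$\sum_pF_p^2\le\gamma$.
\end{proof}

\section{Proof of the main theorem}\label{sec:4}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\beta>0$ and a plaquette of $S$, with column $p_0,\dots,p_H$. We first
justify the three lines of the chain in Section~\ref{ssec:1.3}.

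\emph{Step \eqref{eq:chain1}.} The $k$-th integral equals
$W(J^{k,\beta})-W(J^{k,-\beta})$. The sum telescopes to
$W(\beta)-W(J^{H,-\beta})$, which is $2W(\beta)$ by Lemma~\ref{lem:sign}.

\emph{Step \eqref{eq:chain2}.} This is Lemma~\ref{lem:ginibre} with $J=J^{k,t}$
and $p=p_k$.

\emph{Step \eqref{eq:chain3}.} The factors $\partial_{p_k}W(\beta)$ are
nonnegative, and by Lemma~\ref{lem:cost} each integral is at most
\[
e^{\gamma\beta}\int_{-\beta}^\beta e^{2(\beta-|t|)}\,dt
=e^{\gamma\beta}\bigl(e^{2\beta}-1\bigr).
\]

\emph{Summation over the columns.} The columns of the $RT$ plaquettes of $S$ are
disjoint, and $\partial_pW(\beta)\ge0$ also for the plaquettes outside them.
Adding the $RT$ chains, we obtain
\begin{equation}\label{eq:diff}
W'(\beta)=\sum_{p\in P}\partial_pW(\beta)
\ge RT\,\frac{2e^{-\gamma\beta}}{e^{2\beta}-1}\,W(\beta)
=-RT\,\sigma'(\beta)\,W(\beta).
\end{equation}

\emph{Integration.} Inequality \eqref{eq:diff} holds for every $\beta>0$, so
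$b\mapsto e^{\sigma(b)RT}W(b)$ is nondecreasing on $(0,\infty)$. Since $W\le1$ and
$\sigma(b)\to0$ as $b\to\infty$, this function is at most $1$. That is the upper
bound in \eqref{eq:main}. The lower bound follows from $W(0)=0$ and $W'\ge0$.
Finally, $\gamma<\frac52$ gives
\[
\sigma(\beta)\ge\int_\beta^\infty2e^{-9b/2}\,db=\frac49\,e^{-9\beta/2}.\qedhere
\]
\end{proof}

\begin{remark}[The numerical input]\label{rem:numerics}
Watson's evaluation affects only the constants. The bound
$\varepsilon(\xi)\ge4|\xi|^2/\pi^2$, integrated over the ball of radius
$\sqrt3\,\pi$, gives $v(0)\le\sqrt3\,\pi/8$. Hence $\gamma<7$ and
$\sigma(\beta)\ge\frac29e^{-9\beta}$, which already implies
\cite[Theorem~1.2]{Tom26}.
\end{remark}

\begin{remark}[The dimension and the group]\label{rem:dimension}
Both enter through Lemmas~\ref{lem:flux} and~\ref{lem:cost}. In four dimensions
the column becomes a two-dimensional sheet, and a partly reversed sheet ends on a
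long monopole line, whose energy is not bounded uniformly in the box. For the
gauge group $\ZZ_2$ there is no real shift $a$ with which to spread the flux. So
the argument does not apply to these two models, which are known not to confine
at weak coupling.
\end{remark}

\section{Corollaries}\label{sec:5}

Both corollaries rest on an inequality of Messager, Miracle-Sol\'e and Pfister
\cite{MMSP78}. We include its proof, which uses the substitution of
Section~\ref{sec:2}.

\begin{lemma}[Removal of phases]\label{lem:mmsp}
For $j$ in a finite set, let $M_j\in\ZZ^E$, $\alpha_j\in\RR$ and $|J_j|\le B_j$.
Let $\ex{\cdot}$ and $\ex{\cdot}'$ be the expectations on $\TT^E$ with densities
proportional to $\exp\sum_jJ_j\cos(M_j\cdot\theta-\alpha_j)$ and
$\exp\sum_jB_j\cos(M_j\cdot\theta)$. Then
$|\ex{e^{i\theta_C}}|\le\ex{\cos\theta_C}'$.
\end{lemma}

\begin{proof}
Let $\alpha\in\RR$. Up to a positive factor,
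$\ex{\cos\theta_C}'-\ex{\cos(\theta_C-\alpha)}$ equals
\[
\iint\bigl(\cos\theta'_C-\cos(\theta_C-\alpha)\bigr)
\exp\sum_j\bigl(B_j\cos(M_j\cdot\theta')+J_j\cos(M_j\cdot\theta-\alpha_j)\bigr)
\,d\theta\,d\theta' .
\]
Put $(\theta,\theta')=(\phi+\psi,\phi-\psi)$. The first factor becomes
$2\sin(\phi_C-\frac\alpha2)\sin(\psi_C-\frac\alpha2)$. With
$x=M_j\cdot\phi-\frac{\alpha_j}2$ and $y=M_j\cdot\psi-\frac{\alpha_j}2$, the
$j$-th term of the exponent becomes
$(B_j+J_j)\cos x\cos y+(B_j-J_j)\sin x\sin y$. Expanding the exponential, we
obtain a sum of squares with nonnegative coefficients. Thus
$\ex{\cos(\theta_C-\alpha)}\le\ex{\cos\theta_C}'$, and we maximize over $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
This is Fr\"ohlich's comparison \cite{Fr79}, applied as in \cite{Ch26,Tom26}. Let
$(\theta,U)\in\TT^E\times G^E$ have density proportional to
$w(U)\exp(\beta\sum_p\ReP(e^{i\theta_p}\Tr U_p))$. By the invariance of $w$ and of
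Haar measure, the links $e^{i\theta_e}U_e$ have the law in the statement. The
trace of their holonomy along $C$ is $e^{i\theta_C}\Tr U_C$. Given $U$, the law of
$\theta$ is of the first kind in Lemma~\ref{lem:mmsp}, with plaquette couplings
$\beta|\Tr U_p|\le n\beta$. The conditional expectation of $e^{i\theta_C}$
therefore has modulus at most $W(n\beta)$. Since $|\Tr U_C|\le n$,
Theorem~\ref{thm:main} gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
The Fourier series of $f$ converges uniformly, and $\sigma$ is continuous, so it
suffices to treat trigonometric polynomials. The constant $f_0$ plays no role. By
Lemma~\ref{lem:mmsp} we may replace each $f_m$, $m\ge1$, by $|f_m|=\beta_fc_m$,
where $c_m\ge0$ and $\sum_mc_m\le\sum_mm^2c_m=1$.

Give the term $\cos m\theta_p$ its own coupling $J_{p,m}$, and let $Z(\beta)$ and
$W(\beta)$ now refer to $J_{p,m}=\beta c_m$. The proof of Lemma~\ref{lem:ginibre}
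is unchanged, with pairs $(p,m)$ in place of plaquettes and the hypothesis
$|J_{p,m}|\le\beta c_m$. Along a column we use the couplings $c_mJ^{k,t}_p$ for
odd $m$ and $c_m\beta$ for even $m$. A shift of $\theta_p$ by $\pi$ reverses
exactly the odd harmonics, so Lemma~\ref{lem:sign} holds. In the proof of
Lemma~\ref{lem:cost} the loss is now at most
\[
\sum_{p,m}\bigl(\beta c_m-|J_{p,m}|\cos mF_p\bigr)
\le(\beta-|t|)\sum_mc_m+\frac\beta2\sum_mm^2c_m\sum_pF_p^2
\le\beta-|t|+\frac{\gamma\beta}2 ,
\]
so that lemma holds as well. The $t$-derivative of $W$ along the column is
$\sum_{m\text{ odd}}c_m\partial_{p_k,m}W$, while
$W'(\beta)=\sum_{p,m}c_m\partial_{p,m}W(\beta)$ is a sum of nonnegative terms.
The argument of Section~\ref{sec:4} therefore gives \eqref{eq:diff} and
\eqref{eq:main} for all $\beta>0$, and we take $\beta=\beta_f$.
\end{proof}

\end{document}
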